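\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{The range of Mahler measure on non-reciprocal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Boyd conjectured that the Mahler measures of integer polynomials in any number of variables form a closed set. We prove the conjecture for non-reciprocal polynomials, and so reduce it to the reciprocal ones. The result comes from a finiteness theorem. For every $T$, the irreducible non-reciprocal polynomials of measure at most $T$ all arise from finitely many of them by substituting monomials for the variables and discarding cyclotomic factors. The same holds for irreducible polynomials, reciprocal or not, of bounded positive degree in one of their variables. As an application, the number of real conjugates of a non-reciprocal algebraic number and the angular discrepancy of its conjugates are bounded in terms of its Mahler measure alone. The main tool is a form of Siegel's lemma that controls the number of terms of the solution.
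\end{abstract}

\noindent Mathematics Subject Classification 2020: 11R06, 11C08, 11G50, 11H06

\section{Introduction}

We study integer polynomials whose Mahler measure stays bounded while their degree, and even the number of their variables, is allowed to grow. The opposite regime, where the degree is fixed and the bound tends to infinity, is governed by volume. Chern and Vaaler \cite{CV} counted the polynomials in that regime, and Sinclair and Yattselev \cite{SY1,SY2} determined the statistics of the zeros of a polynomial drawn uniformly from the corresponding star body, first in general and then in the reciprocal case.

Behind \cite{SY2} stands the older problem of describing the set of values that Mahler measure takes on integer polynomials. We give such a description for non-reciprocal polynomials. They turn out to be very far from random: below any bound they fall into finitely many lacunary families, and their measures form a closed set.

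\subsection{Mahler Measure}

Put $\cR_n=\Z[z_1^{\pm1},\dots,z_n^{\pm1}]$, $n\ge0$. This is a unique factorization domain whose units are the signed monomials $\pm z^k$, $k\in\Z^n$. Unless stated otherwise, a \emph{polynomial} is a non-zero element $F=\sum_k\hat F(k)z^k$ of some $\cR_n$. Its \emph{length} is $L(F)=\sum_k|\hat F(k)|$, and its \emph{dimension} $\dim F$ is the dimension of the convex hull of its exponents. Its \emph{Mahler measure} is
\[
M(F)=\exp\int_{\T^n}\log|F|,
\]
where integrals over the torus $\T^n$ are taken with respect to the Haar probability measure. The measure is multiplicative and $M(F)\ge1$. We call $F$ \emph{cyclotomic} if $M(F)=1$. For a tuple $\mathbf F=(F_0,\dots,F_d)$ of elements of $\cR_n$, not all zero, we set
\[
M(\mathbf F)=M(F_0,\dots,F_d)=\exp\int_{\T^n}\log\max_i|F_i|.
\]

Write $F^*(z)=F(z_1^{-1},\dots,z_n^{-1})$. We say that $F$ is \emph{reciprocal} if $F^*/F$ is a unit. An irreducible polynomial that is not reciprocal is coprime to $F^*$. Since $|F^*|=|F|$ on $\T^n$, we always have
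\begin{equation}\label{pair}
M(F,F^*)=M(F).
\end{equation}

\subsection{The Range of Mahler Measure}

Lehmer \cite{Le} asked whether measures can approach $1$ from above. Smyth \cite{S1} showed that $M(f)\ge1.3247\ldots$ for every irreducible non-reciprocal $f$ in one variable. Earlier, Salem \cite{Sa} had proved that the Pisot numbers, which are the measures of their own minimal polynomials, form a closed set.

Boyd \cite{B1} proposed a general statement behind these facts. Let $\LL$ be the set of measures of all polynomials, in any number of variables. \emph{Boyd's conjecture} is that $\LL$ is closed. This would answer Lehmer's question: $\LL$ is countable and closed under multiplication, and if $1$ were a limit point it would be dense in $[1,\infty)$. Boyd also asked whether the measure of an irreducible polynomial must tend to infinity with its dimension.

The closest earlier result is Smyth's theorem \cite{S3} that the measures of the polynomials of length at most a given bound form a closed set; see also \cite{DS} for polynomials with a bounded number of terms. There the bound on the length is a hypothesis. For Pisot numbers in short intervals, explicit lacunary families were found by Dufresnoy and Pisot \cite{DP}, Amara \cite{Am} and Boyd \cite{B3}, and short Salem polynomials are studied in \cite{MS}. Siegel's lemma gives any polynomial of bounded measure a multiple with bounded coefficients \cite{BV}, but says nothing about the number of terms of that multiple. What has been missing, as far as we know, is a passage from bounded measure to bounded length. That is what we provide.

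\subsection{Monomial Substitutions}

This subsection collects three known theorems. A homomorphism $\varphi:\Z^k\to\Z^n$ induces a ring homomorphism $\cR_k\to\cR_n$, $z^v\mapsto z^{\varphi(v)}$, which we also denote by $\varphi$ and call a \emph{substitution}. It commutes with $*$ and increases neither length nor dimension. Let $\nu(\varphi)$ be the least sup-norm of a non-zero vector in the kernel of $\varphi$, with $\nu(\varphi)=\infty$ if $\varphi$ is injective. A sequence of substitutions $\varphi_j:\Z^k\to\Z^{n_j}$ is \emph{generic} if $\nu(\varphi_j)\to\infty$.

\begin{theorem}[Boyd \cite{B2}, Smyth \cite{S2}]\label{kronecker}
A polynomial has measure $1$ if and only if it is a unit times a product of polynomials $\Phi_m(z^v)$, where $\Phi_m$ is the $m$-th cyclotomic polynomial and $v\ne0$.
\end{theorem}

In particular, irreducible cyclotomic polynomials are reciprocal.

\begin{theorem}[Lawton \cite{La}]\label{lawton}
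If $G\in\cR_k$ is non-zero and $\psi_j:\Z^k\to\Z$ is a generic sequence, then $M(\psi_jG)\to M(G)$.
\end{theorem}

\begin{theorem}[Bombieri and Zannier]\label{BZ}
Let $G,G'\in\cR_k$ be coprime over $\Q$. There is a constant $c(G,G')$ such that, for every $\psi:\Z^k\to\Z$ with $\nu(\psi)>c(G,G')$, all common zeros of $\psi G$ and $\psi G'$ in $\C\setminus\{0\}$ are roots of unity.
\end{theorem}

Theorem~\ref{BZ} was conjectured by Schinzel and is proved in Zannier's appendix to \cite{Sc}; see also \cite{BMZ,FGS}.

\section{Main Results}

Throughout, $T\ge1$. We work with two classes of polynomials, each in an arbitrary number of variables.
\begin{itemize}
\item $\cN$ is the class of irreducible non-reciprocal polynomials.
\item $\cW_d$, for $d\ge1$, is the class of irreducible non-cyclotomic polynomials having a variable whose largest and smallest exponents differ by at least $1$ and at most $d$.
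\end{itemize}
The second class contains reciprocal polynomials. For instance, the smallest known limit point $1.2554\ldots$ of $\LL$ is the measure of a reciprocal member of $\cW_2$, see \cite{B1}.

\subsection{Short Representations of Rational Functions}

All our results rest on the following theorem. Its bounds involve neither the degrees nor the number of variables.

\begin{theorem}\label{short}
There is an absolute constant $c_0$ with the following property. If $F,G\in\cR_n$ are non-zero and $M(F,G)\le T$, then $G/F=P/Q$ for some non-zero $P,Q\in\cR_n$ with
\begin{equation}\label{short-bounds}
L(P),\,L(Q)\le\exp(c_0T^9)\qquad\text{and}\qquad \dim P,\,\dim Q\le c_0T^5.
\end{equation}
\end{theorem}

Cantor \cite{Ca}, extending work of Pisot and Salem, proved that an integer power series of bounded characteristic in the disk is rational. Theorem~\ref{short} may be seen as a uniform companion of that result, in which the characteristic bounds the complexity of the rational function.

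Let $F\in\cN$ and take $G=F^*$, $T=M(F)$, as \eqref{pair} allows. Then $F$ divides $Q$. The Newton polytope of a product is the sum of the Newton polytopes of the factors, so
\begin{equation}\label{dimension}
\dim F\le c_0M(F)^5,\qquad F\in\cN.
\end{equation}
This answers Boyd's question on dimension in the non-reciprocal case. The exponent $5$ cannot be lowered below $2$, since $M(1+z_1+\dots+z_n)\le\sqrt{n+1}$.

\subsection{Polynomials of Bounded Measure}

\begin{theorem}\label{finite}
Let $\cK$ be $\cN$ or $\cW_d$. For every $T$ there is a finite set $\mathcal G\subset\cK$ of polynomials of measure at most $T$ such that every $F\in\cK$ with $M(F)\le T$ satisfies
\begin{equation}\label{family}
CF=\varphi G
\end{equation}
for some $G\in\mathcal G$, some substitution $\varphi$ and some cyclotomic polynomial $C$.
\end{theorem}

In one variable the theorem says that an irreducible non-reciprocal $f$ with $M(f)\le T$ is the non-cyclotomic part of $G(z^{r_1},\dots,z^{r_k})$, with $G$ taken from a finite list. The factor $C$ cannot be dispensed with. The polynomial $z^N-z^{N-1}-\dots-1$ has measure less than $2$ and length $N+1$, and it becomes short only after multiplication by $z-1$.

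The minimal polynomial of a Pisot number is non-reciprocal unless that number is a quadratic unit. Hence the Pisot numbers in \emph{any} bounded interval are zeros of polynomials from finitely many lacunary families.

\subsection{Closed Sets of Measures}

Recall that the derived set of $E\subset\R$ is its set of limit points, and that the $k$-th derived set is obtained by iterating this operation $k$ times.

\begin{theorem}\label{closed}
Let $\cK$ be $\cN$ or $\cW_d$. The set $M(\cK)=\{M(F):F\in\cK\}$ is closed, and every point of its $k$-th derived set is the measure of a member of $\cK$ of dimension at least $k+1$. In particular, the $k$-th derived set of $M(\cN)$ has no point below $((k+1)/c_0)^{1/5}$.
\end{theorem}

Let $\LL_0\subset\LL$ be the set of measures of polynomials that have no reciprocal irreducible factor.

\begin{theorem}\label{boyd}
The set $\LL_0$ is closed. It is the closure of the set of measures of those polynomials in one variable that have no reciprocal irreducible factor. Moreover, Boyd's conjecture holds if and only if $\LL$ contains every finite limit of measures of reciprocal polynomials.
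\end{theorem}

Smyth's theorem reduced Lehmer's question to reciprocal polynomials, and Theorem~\ref{boyd} does the same for Boyd's conjecture. We do not settle either problem for reciprocal polynomials in general. For these $F^*/F$ is a unit, and Theorem~\ref{short} gives no information. Nor do we determine the least limit point of $M(\cN)$, for which the natural candidate is $M(1+z_1+z_2)=1.3813\ldots$.

\subsection{Distribution of Zeros}

\begin{theorem}\label{zeros}
Let $f\in\Z[z]$ be irreducible and non-reciprocal, of degree $N$, with $M(f)\le T$. Then $f$ has at most $2\exp(c_0T^9)$ real zeros. Furthermore, the number $N_f(\alpha,\beta)$ of its zeros in a sector $\alpha\le\arg z<\beta$, where $0<\beta-\alpha\le2\pi$, satisfies
\begin{equation}\label{discrepancy}
\Big|N_f(\alpha,\beta)-\frac{\beta-\alpha}{2\pi}N\Big|\le c(T),
\end{equation}
with $c(T)$ depending only on $T$.
\end{theorem}

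For fixed $T$, the estimates of Erd\H os--Tur\'an type give $O(\sqrt{N\log N})$ in \eqref{discrepancy}, see \cite{Mi}. In the real Mahler ensembles the expected number of real zeros grows like $\log N$ \cite{SY1,SY2}. Thus non-reciprocal integer polynomials of bounded measure are more rigid than the continuous model suggests.

\section{Proofs}

\subsection{Proof of Theorem~\ref{short}}

We first multiply $F$ and $G$ by a common factor that makes them small in $\ell^2$. We then choose a small set of exponents for $P$ and $Q$, and finally find their coefficients by the geometry of numbers.

The first step is the easy half of Szeg\H o's theorem in the form given by Helson and Lowdenslager \cite{HL}. It takes the place of the Blaschke products of \cite{Sa,S1}. Order $\Z^n$ lexicographically, so that the lowest term of a product is the product of the lowest terms. Let $\|\cdot\|_2$ be the norm of $L^2(\T^n)$, which is also the $\ell^2$ norm of the coefficients.

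\begin{lemma}\label{szego}
If $M(F,G)\le T$, there is a Laurent polynomial $U$ with real coefficients, whose lowest term is the constant $1$, such that
\[
\|FU\|_2^2+\|GU\|_2^2\le4T^2.
\]
\end{lemma}
\begin{proof}
Put $w=|F|^2+|G|^2$, so that $\int\log w\le\log(2T^2)$. By monotone convergence there is $\varepsilon>0$ for which $v_0:=\int\log(w+\varepsilon)$ is less than $\log(3T^2)$. The function $\log(w+\varepsilon)$ is real, continuous and invariant under $z\mapsto\bar z$. A Fej\'er mean $v$ of high order therefore approximates it uniformly to within $1/10$, and has the form
\[
v=v_0+V+\overline V\qquad\text{on }\T^n,
\]
where $V$ is a Laurent polynomial with real coefficients and lexicographically positive exponents. Hence
\[
w\,|e^{-V}|^2=we^{v_0-v}\le3e^{1/10}T^2<4T^2
\]
on $\T^n$. The series $\sum_m(-V)^m/m!$ converges uniformly, and a sufficiently long partial sum serves as $U$.
\end{proof}

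The second step is an increment argument of the kind used in additive combinatorics, compare \cite{GS}. For a function $\mu$ on $\Z^n$ and a set $E$, write $\mu(E)=\sum_{k\in E}\mu(k)$.

\begin{lemma}\label{support}
Let $\mu\ge0$ satisfy $\mu(\Z^n)\le1$, and let $t\ge4$ be an integer. There is a non-empty set $S\subset\Z^n$, contained in a subgroup generated by at most $t$ elements, such that $|S|\le t^{5t^2}$ and
\begin{equation}\label{few-rows}
\#\{k\in\Z^n:\mu(k-S)>1/t\}\le(1+1/t)|S|.
\end{equation}
\end{lemma}
\begin{proof}
Given $k_1,\dots,k_i\in\Z^n$ and an integer $m\ge1$, put
\[
B_i(m)=\{a_1k_1+\dots+a_ik_i:\ a_l\in\Z,\ |a_l|\le m\},\qquad B_0(m)=\{0\}.
\]
Then $B_i(m)+B_i(m')=B_i(m+m')$, and $B_i(jm)$ is covered by $(2j+1)^i$ translates of $B_i(m)$. If $i\le t$, there is an integer $j$ with $1\le j\le t^4$ and
\begin{equation}\label{growth}
|B_i((j+1)m)|\le(1+1/t)\,|B_i(jm)|.
\end{equation}
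Otherwise we would have
\[
2^{t^3}\le(1+1/t)^{t^4}<\frac{|B_i((t^4+1)m)|}{|B_i(m)|}\le(2t^4+3)^t,
\]
which is false for $t\ge4$.

Start with $i=0$ and $m_0=1$. At stage $i$ the elements $k_1,\dots,k_i$ and the integer $m_i$ have been chosen. Take $j$ as in \eqref{growth} for $m=m_i$, and put
\[
m_{i+1}=jm_i,\qquad \Sigma_i=B_i(m_i),\qquad S_i=B_i(m_{i+1}).
\]
Thus $|S_i+\Sigma_i|\le(1+1/t)|S_i|$. If every $k$ with $\mu(k-S_i)>1/t$ lies in $S_i+\Sigma_i$, we stop, and \eqref{few-rows} holds for $S=S_i$.

If not, choose $k_{i+1}\notin S_i+\Sigma_i$ with $\mu(k_{i+1}-S_i)>1/t$. The sets $\Sigma_i$ and $k_{i+1}-S_i$ are disjoint, and both lie in $\Sigma_{i+1}=B_{i+1}(m_{i+1})$. Hence
\[
\mu(\Sigma_{i+1})>\mu(\Sigma_i)+1/t.
\]
As the total mass is at most $1$, the process stops at a stage $i\le t-1$. At that stage $m_{i+1}\le t^{4t}$, so $|S|\le(2t^{4t}+1)^t\le t^{5t^2}$.
\end{proof}

The third step is our version of Siegel's lemma. The number of inequalities to be solved is not bounded in terms of the number of unknowns, but by \eqref{few-rows} all except about $|S|$ of them are nearly free. To exploit this we combine Minkowski's theorem with \v Sid\'ak's inequality, an idea due to Gluskin \cite{Gl}. That inequality \cite{Si} states that any centered jointly Gaussian variables $Y_1,\dots,Y_m$ satisfy
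\[
\Pr\big(|Y_l|\le u_l\text{ for all }l\big)\ge\prod_{l=1}^m\Pr\big(|Y_l|\le u_l\big).
\]

\begin{lemma}\label{siegel}
Let $A,B$ be Laurent polynomials in $n$ variables with real coefficients such that $\|A\|_2^2+\|B\|_2^2\le4T^2$. Put
\[
\lambda=20000\,T^4,\qquad t=\lceil2\lambda\log\lambda\rceil.
\]
There are $P,Q\in\cR_n$, not both zero, of length at most $36T\,t^{5t^2}$ and with exponents in a subgroup of rank at most $t$, such that every coefficient of $QA-PB$ has absolute value at most $1/2$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{support} to $\mu(k)=(\hat A(k)^2+\hat B(k)^2)/(4T^2)$, and put $s=|S|$ and $\rho_k=\mu(k-S)$. Then
\[
0\le\rho_k\le1,\qquad\sum_k\rho_k\le s,
\]
and only finitely many $\rho_k$ are non-zero. Identify the pairs $(P,Q)$ of real Laurent polynomials supported on $S$ with vectors $x\in\R^{2s}$. The coefficient of $z^k$ in $QA-PB$ is a linear form $\langle a_k,x\rangle$ with $|a_k|^2=4T^2\rho_k$.

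Set $\sigma=25T$, so that $\lambda=32T^2\sigma^2$, and consider the symmetric convex body
\[
K=\big\{x\in\R^{2s}:\ \|x\|_\infty\le\sqrt2\,\sigma,\ \ |\langle a_k,x\rangle|\le1/2\text{ for all }k\big\}.
\]
Let $X\in\R^{2s}$ have independent centered Gaussian coordinates of variance $\sigma^2$. A standard Gaussian variable $Z$ satisfies $\Pr(|Z|\le u)^2\ge1-e^{-u^2/2}$, because a square contains its inscribed disk. For the coordinate conditions in $K$ we have $u^2/2=1$. For the condition indexed by $k$ we have $u^2/2=y_k:=1/(\lambda\rho_k)$. \v Sid\'ak's inequality gives
\begin{equation}\label{sidak}
\Pr(X\in K)^{-2}\le(1-e^{-1})^{-2s}\prod_{k:\,\rho_k>0}\Big(1+\frac1{e^{y_k}-1}\Big).
\end{equation}

We bound the factors using $e^y-1\ge ye^{y/2}\ge y$. Every factor in the product is at most $1+\lambda$. By \eqref{few-rows}, and since $t\ge\log(1+\lambda)$, the factors with $\rho_k>1/t$ contribute at most
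\[
(1+\lambda)^{(1+1/t)s}\le(2e\lambda)^s.
\]
If $0<\rho_k\le1/t$, then $y_k\ge2\log\lambda$, and so
\[
\frac1{e^{y_k}-1}\le\lambda\rho_k\,e^{-y_k/2}\le\rho_k.
\]
These factors contribute at most $\exp(\sum_k\rho_k)\le e^s$. Since $2e^2(1-e^{-1})^{-2}<38$, it follows from \eqref{sidak} that $\Pr(X\in K)\ge(38\lambda)^{-s/2}$.

The density of $X$ is at most $(2\pi\sigma^2)^{-s}$. Therefore
\[
\operatorname{vol}(K)\ge\Big(\frac{2\pi\sigma^2}{\sqrt{38\lambda}}\Big)^s=\Big(\frac{1250\pi}{\sqrt{760000}}\Big)^s>4^s=2^{2s}.
\]
By Minkowski's theorem $K$ contains a non-zero integer point $(P,Q)$. Its coordinates are at most $\sqrt2\,\sigma<36T$ in absolute value, and the bounds on length and rank follow from those on $S$.
\end{proof}

\begin{lemma}
Under the conditions of Theorem~\ref{short}, there are non-zero $P,Q$ that satisfy $QG=PF$ and \eqref{short-bounds}.
\end{lemma}
\begin{proof}
Take $U$ from Lemma~\ref{szego}, and apply Lemma~\ref{siegel} to $A=GU$ and $B=FU$. Every coefficient of $(QG-PF)U$ is then at most $1/2$ in absolute value. If $QG-PF$ were non-zero, its lowest coefficient would be a non-zero integer, and this integer would also be the lowest coefficient of $(QG-PF)U$. Hence $QG=PF$.

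As $F$ and $G$ are non-zero and $(P,Q)\ne(0,0)$, both $P$ and $Q$ are non-zero. Finally, $t=O(T^4\log 2T)$, which gives \eqref{short-bounds}.
\end{proof}

\subsection{Proof of Theorem~\ref{finite}}

We begin by extending Theorems~\ref{lawton} and~\ref{BZ} to substitutions with values in $\Z^n$.

\begin{lemma}\label{generic}
Let $\varphi_j:\Z^k\to\Z^{n_j}$ be a generic sequence.
\begin{itemize}
\item[(i)] If $G\in\cR_k$ is non-zero, then $M(\varphi_jG)\to M(G)$.
\item[(ii)] If $G_0,\dots,G_d\in\cR_k$ have no common non-unit factor, then for all large $j$ every common divisor of $\varphi_jG_0,\dots,\varphi_jG_d$ is cyclotomic.
\end{itemize}
\end{lemma}
\begin{proof}
Observe that for fixed $j$ and $b$ we have $\nu(\psi\varphi_j)\ge\min\{b,\nu(\varphi_j)\}$ for every $\psi:\Z^{n_j}\to\Z$ with $\nu(\psi)$ large enough. Indeed, $\psi$ only has to be non-zero on finitely many non-zero vectors.

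(i) For large $j$ we have $\varphi_jG\ne0$. By the observation and Theorem~\ref{lawton}, we can choose $\psi_j:\Z^{n_j}\to\Z$ such that the sequence $\psi_j\varphi_j$ is generic and $|M(\psi_j\varphi_jG)-M(\varphi_jG)|<1/j$. Applying Theorem~\ref{lawton} to $G$ proves the claim.

(ii) We may assume that $G_0\neq0$. Each irreducible factor of $G_0$ over $\Q$ fails to divide some $G_i$, and so divides $G'=\sum_{i\ge1}a^iG_i$ for only finitely many integers $a$. Fix $a$ such that $G_0$ and $G'$ are coprime over $\Q$. Let $b$ exceed $c(G_0,G')$ and the diameters of the supports of all the $G_i$.

Take $j$ with $\nu(\varphi_j)\ge b$, and let $D$ be a common divisor of the $\varphi_jG_i$. If $\nu(\psi)$ is large, then $\nu(\psi\varphi_j)\ge b$. By Theorem~\ref{BZ}, all zeros of $\psi D$ in $\C\setminus\{0\}$ are roots of unity. Moreover, $\psi\varphi_jG_i$ has the same coefficients as $G_i$, so the content of $\psi D$ divides all these coefficients and equals $1$. Hence $M(\psi D)=1$. Letting $\nu(\psi)\to\infty$ gives $M(D)=1$.
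\end{proof}

The next lemma joins Theorem~\ref{short} to a descent on the number of variables. Similar descents are used for polynomials of bounded length in \cite{FGS,S3}.

\begin{lemma}\label{tuples}
Let $\mathbf F^{(j)}$, $j\ge1$, be $(d+1)$-tuples with entries in $\cR_{n_j}$. Suppose that the entries of each tuple have no common non-unit factor and that $M(\mathbf F^{(j)})\le T$. Then, along a subsequence,
\[
C_j\mathbf F^{(j)}=\varphi_j\mathbf G
\]
for a fixed tuple $\mathbf G$, a generic sequence $\varphi_j$ and cyclotomic polynomials $C_j$.
\end{lemma}
\begin{proof}
After passing to a subsequence and reordering the entries, we may assume that $F^{(j)}_0\ne0$. Apply Theorem~\ref{short} to each non-zero quotient $F^{(j)}_i/F^{(j)}_0$ and bring the results to a common denominator. This gives a non-zero tuple $\mathbf H^{(j)}$, proportional to $\mathbf F^{(j)}$, whose entries have length at most $\exp(dc_0T^9)$.

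Only finitely many lists of coefficients can occur in these tuples. Introducing one variable for each term, we obtain along a subsequence
\[
\mathbf H^{(j)}=\varphi_j\mathbf H,
\]
where $\mathbf H$ is a fixed tuple with entries in some $\cR_k$. Among all representations of this form, along all subsequences, take one with $k$ minimal.

We claim that $\varphi_j$ is then generic. If it were not, one non-zero vector $v$ would lie in the kernel of infinitely many $\varphi_j$. Since $\Z^{n_j}$ is torsion-free, we may take $v$ primitive. These $\varphi_j$ would factor through $\Z^k/\Z v\cong\Z^{k-1}$, contrary to the choice of $k$.

Divide $\mathbf H$ by the greatest common divisor of its entries and call the result $\mathbf G$. The tuple $\varphi_j\mathbf G$ is non-zero and proportional to $\mathbf F^{(j)}$. As the entries of $\mathbf F^{(j)}$ have no common factor, unique factorization gives $\varphi_j\mathbf G=C_j\mathbf F^{(j)}$ with $C_j\in\cR_{n_j}$. By Lemma~\ref{generic}(ii), $C_j$ is cyclotomic for all large $j$.
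\end{proof}

\begin{lemma}\label{compact}
Let $\cK$ be $\cN$ or $\cW_d$, and let $F^{(j)}\in\cK$ have bounded measure. Then there are $G\in\cK$, a generic sequence $\varphi_j$ and cyclotomic polynomials $C_j$ such that, along a subsequence,
\begin{equation}\label{limit}
C_jF^{(j)}=\varphi_jG\qquad\text{and}\qquad M(F^{(j)})=M(\varphi_jG)\to M(G).
\end{equation}
\end{lemma}
\begin{proof}
We first obtain $C_jF^{(j)}=\varphi_jH$ with a fixed polynomial $H$ that need not lie in $\cK$.

For $\cK=\cN$, apply Lemma~\ref{tuples} to the pairs $(F^{(j)},F^{(j)*})$. They are coprime, and their measure is bounded by \eqref{pair}. Let $H$ be the first entry of $\mathbf G$.

For $\cK=\cW_d$, rename the variables and multiply by a unit so that
\[
F^{(j)}=\sum_{i=0}^dF^{(j)}_i(z)\,w^i,
\]
with at least two non-zero coefficients $F_i^{(j)}$. These coefficients have no common non-unit factor, because $F^{(j)}$ is irreducible. The coefficients of a complex polynomial of degree at most $d$ are bounded by $2^d$ times its Mahler measure. Applying this in $w$ and integrating the logarithm over $z$ gives
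\[
M(F_0^{(j)},\dots,F_d^{(j)})\le2^dM(F^{(j)}).
\]
Now apply Lemma~\ref{tuples}, put $H=\sum_iG_iw^i$, and extend $\varphi_j$ by $w\mapsto w$. The extended sequence is still generic.

In both cases write $H=CD_1\cdots D_r$, where $C$ is cyclotomic and the $D_i$ are irreducible and non-cyclotomic. For large $j$, the polynomial $\varphi_jC$ is cyclotomic by Theorem~\ref{kronecker}, and $M(\varphi_jD_i)>1$ by Lemma~\ref{generic}(i). So each $\varphi_jD_i$ has a non-cyclotomic irreducible factor. On the other hand, $C_jF^{(j)}$ has exactly one such factor, counted with multiplicity. Hence $r=1$. With $G=D_1$ and new cyclotomic polynomials $C_j$ we get $C_jF^{(j)}=\varphi_jG$, and Lemma~\ref{generic}(i) completes \eqref{limit}.

It remains to check that $G\in\cK$. Let $\cK=\cN$. If $G$ were reciprocal, then $\varphi_jG$ would be reciprocal too, and it would have the two non-associate non-cyclotomic factors $F^{(j)}$ and $F^{(j)*}$. This is impossible. Now let $\cK=\cW_d$. The exponents of $w$ in $G$ differ by at most $d$, because $G$ divides $H$. They are not all equal, because $F^{(j)}$ divides $\varphi_jG$.
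\end{proof}

\begin{lemma}
Under the conditions of Theorem~\ref{finite}, \eqref{family} holds with a finite set $\mathcal G$.
\end{lemma}
\begin{proof}
The members of $\cK$ of measure at most $T$ form a countable set, which we may assume to be infinite. List them as $G^{(1)},G^{(2)},\dots$. If the claim fails, then for each $j$ there is $F^{(j)}\in\cK$ of measure at most $T$ that satisfies \eqref{family} with none of $G^{(1)},\dots,G^{(j)}$. The polynomial $G$ given by Lemma~\ref{compact} has $M(G)\le T$, so $G=G^{(i)}$ for some $i$. Then \eqref{limit} contradicts the choice of $F^{(j)}$ for $j\ge i$.
\end{proof}

\subsection{Proof of Theorem~\ref{closed}}

Let $E_k$ be the set of measures of the members of $\cK$ of dimension at least $k$. Then $E_1=M(\cK)$. We show that every limit point of $E_k$ lies in $E_{k+1}$.

Take $F^{(j)}\in\cK$ of dimension at least $k$ whose measures are distinct and converge. By Lemma~\ref{compact} the limit is $M(G)$ for some $G\in\cK$ as in \eqref{limit}, and
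\[
\dim G\ge\dim\varphi_jG\ge\dim F^{(j)}\ge k.
\]
Suppose that $\dim G=k$. The differences of the exponents of $G$ then generate a group $\Gamma$ of rank $k$. Its image under $\varphi_j$ also has rank $k$, so $\varphi_j$ is injective on $\Gamma$. An injective homomorphism of lattices is dual to a surjective homomorphism of tori, which preserves Haar measure. Hence $M(F^{(j)})=M(\varphi_jG)=M(G)$ along the subsequence, although these measures are distinct. Thus $\dim G\ge k+1$.

It follows that $E_1$ contains its limit points and, by induction, that its $k$-th derived set lies in $E_{k+1}$. The last assertion of the theorem follows from \eqref{dimension}. \qed

\subsection{Proof of Theorem~\ref{boyd}}

The set $\LL_0$ consists of the finite products of elements of $M(\cN)$, the empty product included. The set $M(\cN)$ is closed and does not contain $1$, so a bounded sequence of such products has a bounded number of factors. Along a subsequence the number of factors is constant and each factor converges in $M(\cN)$. Hence $\LL_0$ is closed.

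Next, let $F\in\cN$, and let $\psi_j$ be a generic sequence with values in $\Z$. A reciprocal factor of $\psi_jF$ also divides $\psi_jF^*$. For large $j$ it is therefore cyclotomic, by Lemma~\ref{generic}(ii). Removing the cyclotomic factors of $\psi_jF$ leaves a polynomial $f_j$ in one variable with no reciprocal irreducible factor, and $M(f_j)=M(\psi_jF)\to M(F)$. Taking products proves the second assertion.

Finally, every polynomial is a product $F'F''$, where $F'$ has no reciprocal irreducible factor and $F''$ is reciprocal. Given a convergent sequence in $\LL$, pass to a subsequence along which both $M(F')$ and $M(F'')$ converge. The first limit lies in $\LL_0$. If the second lies in $\LL$, then so does their product. This proves that the condition in the theorem is sufficient, and its necessity is clear. \qed

\subsection{Proof of Theorem~\ref{zeros}}

By Theorem~\ref{short}, $f$ divides a polynomial with at most $\exp(c_0T^9)$ terms. Since $f(0)\ne0$, Descartes' rule of signs gives the bound on the number of real zeros.

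By Theorem~\ref{finite}, there is a cyclotomic $C\in\Z[z]$ with $C(0)\ne0$ such that $Q=Cf$ has at most $k$ terms, where $k$ depends only on $T$. We count zeros with multiplicity. As $N_f=N_Q-N_C$, the estimate \eqref{discrepancy} follows from the next two lemmas. The first is well known, see \cite{Ha}.

\begin{lemma}
It holds that $\big|N_Q(\alpha,\beta)-\frac{\beta-\alpha}{2\pi}\deg Q\big|\le k$.
\end{lemma}
\begin{proof}
By a small rotation of the sector we may assume that $Q$ has no zeros on its boundary rays. On such a ray, choose a unimodular constant $\omega$ for which $\operatorname{Im}(\omega Q)$ is not identically zero. This is a real polynomial in $|z|$ with at most $k$ terms, so it has at most $k-1$ positive zeros. Hence the argument of $Q$ changes by at most $k\pi$ along the ray. Along a large circular arc joining the two rays it changes by $(\beta-\alpha)\deg Q+o(1)$. The argument principle gives the claim.
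\end{proof}

\begin{lemma}
It holds that $N_C(\alpha,\beta)=\frac{\beta-\alpha}{2\pi}\deg C+O_k(1)$.
\end{lemma}
\begin{proof}
We use Mann's theorem \cite{Ma}: if a sum $\sum_ic_i\zeta_i$ of at most $k$ roots of unity with non-zero rational coefficients vanishes, and no proper non-empty subsum vanishes, then $(\zeta_i/\zeta_l)^{k!}=1$ for all $i,l$. By a \emph{coset} we mean a coset of a finite subgroup of the unit circle.

Let $R=\sum_ic_iz^{n_i}$ be a non-zero integer polynomial with at most $k$ terms, and let $\xi$ be a root of unity with $R(\xi)=0$. Split $R(\xi)$ into minimal vanishing subsums, and record the values $\xi^{n_i-n_l}$ for $i,l$ in the same subsum. By Mann's theorem there are $O_k(1)$ possibilities for the splitting and these values. The points that give the recorded values form a coset, and all of them are zeros of $R$. Thus the roots of unity at which $R$ vanishes form a union of $O_k(1)$ cosets.

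No root of unity is a zero of $f$. So the zeros of $C$ are exactly the roots of unity at which $Q$ vanishes, with the same multiplicities. Put $R_m=(z\,d/dz)^mQ$. A non-zero zero $\xi$ of $Q$ has multiplicity less than $k$, because a Vandermonde matrix with distinct nodes is invertible. That multiplicity is the number of $m<k$ such that $R_0(\xi)=\dots=R_m(\xi)=0$.

An intersection of cosets is a coset or is empty. By inclusion and exclusion, the multiplicity function of $C$ is therefore a sum of $O_k(1)$ indicator functions of cosets, taken with signs. A coset $X$ has $\frac{\beta-\alpha}{2\pi}|X|+O(1)$ points in the sector, and the signed sum of the numbers $|X|$ is $\deg C$. This proves the lemma.
\end{proof}

\end{document}
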